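\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{tikz}
\usepackage{hyperref}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\mO}{\mathcal O}
\newcommand{\Sk}{\widetilde{\Sigma}_k}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title[Brill--Noether theory and reality for sectorial covers]{Brill--Noether theory and reality for sectorial covers of the projective line}
\author{Claude}
\date{Autonomous unpublished manuscript}

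\begin{document}

\begin{abstract}
Let $k\geq 3$ and let $P$ be a real squarefree polynomial of degree $2g$ that is positive on $(-\infty,0]$. We attach to $P$ a smooth genus $g$, degree $k$ cover of $\PP^1$, totally ramified over $0$ and $\infty$ and simply branched at the roots of $P$. We prove that on \emph{every} such cover all transmission loci, and hence all splitting loci, have the expected dimension, and that the finite ones consist of distinct \emph{real} line bundles. For $k\geq g/2+1$ every such curve is Brill--Noether general, and when $\rho=0$ all of Castelnuovo's linear series are real. This is an analogue of the Shapiro conjecture for smooth curves of arbitrary genus. Both reality and the dimension bounds follow from one contour integral. In particular, we obtain a proof of the Brill--Noether theorem that uses no degeneration, no auxiliary surface and no genericity assumption.
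\end{abstract}

\maketitle

\section{Introduction}

The maps from a smooth curve $C$ of genus $g$ to projective spaces are governed by the varieties
\[
W^r_d(C)=\{L\in\Pic^d(C): h^0(C,L)\geq r+1\}.
\]
For a general curve, Griffiths--Harris \cite{GH} showed that $W^r_d(C)$ has dimension $\rho(g,r,d)=g-(r+1)(g-d+r)$, and Gieseker \cite{Gie} showed that its singular points lie in $W^{r+1}_d(C)$. There is a parallel theory for degree $k$ covers $f:C\to\PP^1$, in which line bundles are sorted by the splitting type of $f_*L$ \cite{Lar,CPJ,LLV}. Its finest form concerns covers totally ramified at two points $p$ and $q$. Pflueger \cite{Pfl} attaches to each element $\tau$ of the extended affine symmetric group $\Sk$ a \emph{transmission locus} $W^\tau(C,p,q)$, which prescribes lower bounds for all of the numbers $h^0(L(ap-bq))$. He proved that on a general cover its codimension is at least the length $\inv_k(\tau)$. Aggarwal \cite{Agg} then proved existence, normality and irreducibility, and counted the points of the finite loci; Bud--Haburcak \cite{BH} give another treatment for one marked point.

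These theorems concern a general curve, and it is hard to tell whether a given smooth curve satisfies them. Arguments by degeneration, including tropical ones \cite{CDPR}, produce curves close to the boundary of moduli. Clemens \cite{Cle} gave an infinitesimal argument at the general curve. Other examples come from surfaces: Lazarsfeld \cite{Laz} used K3 surfaces of Picard rank one, Arbarello--Bruno--Farkas--Sacc\`a \cite{ABFS} used an explicit linear system on a rational surface, and Farkas--Feyzbakhsh--Rojas \cite{FFR} found $k$-gonal versions of both constructions.

In genus zero much more is known. Linear series on $\PP^1$ with prescribed ramification have the expected dimension wherever the ramification points are placed \cite{EH}. If these points are real and the expected dimension is zero, then all of the solutions are real and distinct. This is the conjecture of B.~and M.~Shapiro, proved by Eremenko--Gabrielov \cite{EG} for pencils and by Mukhin--Tarasov--Varchenko \cite{MTV1,MTV2} in general. For smooth curves of positive genus, degeneration produces some real curves on which a finite Brill--Noether problem has only real solutions \cite{Oss,CC}, but again only near the boundary.

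In this paper we show that both features of the genus zero theory hold on an explicit family of smooth covers of every genus. Fix $k\geq3$ and $g\geq 1$. Call $P\in\RR[y]$ \defi{admissible} if it has degree $2g$, has distinct complex roots, and is positive on $(-\infty,0]$. Over the cut plane $\Omega=\CC\setminus(-\infty,0]$, take the double cover $z^2=P(y)$ together with $k-2$ copies of $\Omega$. Glue the $k$ sheets cyclically along the cut, with the two sheets of the double cover adjacent. We call the result the \defi{sectorial cover} $f:C_P\to\PP^1$ (see Section~\ref{sec:construction}). It is a smooth real curve of genus $g$, totally ramified at the real points $q=f^{-1}(0)$ and $p=f^{-1}(\infty)$.

\begin{thm}\label{thm:main}
Let $C=C_P$ be any sectorial cover of degree $k$ and genus $g$, and let $\tau\in\Sk$.
\begin{enumerate}
\item If $\inv_k(\tau)>g$, then $W^\tau(C,p,q)$ is empty. Otherwise it is non-empty of pure dimension $g-\inv_k(\tau)$.
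\item If $\inv_k(\tau)=g$, then $W^\tau(C,p,q)$ is reduced and all of its points are real. They are as many as the reduced words for $\tau+\chi_\tau$, where $\chi_\tau$ is the shift of $\tau$.
\item $W^\tau(C,p,q)$ is smooth at every real line bundle whose transmission permutation is exactly $\tau$. Each of its irreducible components contains a real point and is generically reduced.
\end{enumerate}
\end{thm}

The splitting locus $W^{\vec e}(C)$ is the transmission locus of a permutation of length $u(\vec e)=h^1(\PP^1,\mathcal{E}nd\,\mO(\vec e))$ \cite[\S6]{Pfl}. So on every sectorial cover $W^{\vec e}(C)$ has dimension $g-u(\vec e)$, and it consists of real line bundles when $u(\vec e)=g$. For large $k$ we obtain a statement about the classical loci. We write $\overline L$ for the complex conjugate of a line bundle $L$.

\begin{thm}\label{thm:classical}
Let $C=C_P$ be any sectorial cover of degree $k\geq g/2+1$, and let $r\geq0$ and $g-d+r\geq0$.
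\begin{enumerate}
\item For every line bundle $L$ on $C$, the multiplication map
\[
H^0(\overline L)\otimes H^0(\omega_C\otimes L^{-1})\longrightarrow H^0(\omega_C\otimes\overline L\otimes L^{-1})
\]
is injective.
\item $W^r_d(C)$ has pure dimension $\rho(g,r,d)$, and is empty exactly when $\rho(g,r,d)<0$.
\item If $\rho(g,r,d)=0$, then $W^r_d(C)$ consists of $g!\prod_{i=0}^r\frac{i!}{(g-d+r+i)!}$ distinct line bundles, all of them real.
\end{enumerate}
\end{thm}

\begin{rmk}\label{rmk:scope}
The dimension upper bounds, reality and reducedness are proved here without appeal to any earlier Brill--Noether theorem. Over $\CC$ they give a new proof of the dimension bounds of \cite{GH,Lar,CPJ,Pfl}. Non-emptiness and the numbers of points are quoted from \cite{Agg} for Theorem~\ref{thm:main} and from \cite{ACGH} for Theorem~\ref{thm:classical}. We make no claim about smoothness at all non-real points, or about irreducibility, for every $P$.
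\end{rmk}

When the roots of $P$ are real, the curves can be drawn in the plane.

\begin{example}\label{ex:slits}
Choose any real numbers $0<r_1<\dots<r_{2g}$, and remove from the upper half-plane the $g$ segments $e^{i\pi/k}[r_{2j-1},r_{2j}]$ (Figure~\ref{fig:slits}). The Schottky double of this domain is $C_P$ for $P=\prod_j(y-r_j^k)$. Thus for $k\geq g/2+1$ the double is Brill--Noether general, whatever the lengths and positions of the segments. For instance, if $g=4$, then its two trigonal pencils are real and distinct, so its canonical model always lies on a smooth quadric with real rulings. If $g=16$ and $k\geq 9$, then all $24024$ of its series $g^3_{15}$ are real.
\end{example}

\begin{figure}[ht]
\centering
\begin{tikzpicture}
\fill[gray!12] (-3,0) rectangle (5.5,3);
\draw (-3,0)--(5.5,0);
\draw[dotted] (0,0)--(30:5.9);
\draw[line width=1.6pt] (30:1.4)--(30:2.1);
\draw[line width=1.6pt] (30:2.4)--(30:2.7);
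\draw[line width=1.6pt] (30:3.2)--(30:4.4);
\draw[line width=1.6pt] (30:4.8)--(30:5.4);
\draw (0.9,0) arc (0:30:0.9);
\node at (1.4,0.3) {\small$\pi/k$};
\fill (0,0) circle (1.5pt) node[below] {$q$};
\end{tikzpicture}
\caption{A domain whose double is a sectorial cover of genus $4$. The point $p$ is at infinity.}
\label{fig:slits}
\end{figure}

\begin{rmk}
It is not enough for a cover and its branch points to be real. Let $R$ be a real polynomial of degree $k\geq4$ with $k-1$ distinct real critical values, all outside $[-2,2]$. On the curve $y+y^{-1}=R(z)$, the function $y$ is totally ramified over $0$ and $\infty$ and has only real branch points. But this curve is hyperelliptic of genus $k-1\geq3$.
\end{rmk}

The earlier result closest in form to ours is the theorem of Mukhin--Tarasov--Varchenko on discrete Wronskians with imaginary step \cite{MTV3}. It says that a space of quasi-exponentials with real exponents is real if its discrete Wronskian is real and has all of its roots within half a step of the real axis. Admissibility is the multiplicative counterpart of this condition, with the passage from one sheet to the next playing the role of the step. Their proof uses the Bethe ansatz, which does not appear here.

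\subsection{Proof technique and outline of the paper}
We replace the Petri map of $L$ by a map pairing sections of the twists of $\overline L$ with sections of the twists of $\omega_C\otimes L^{-1}$. Its source has dimension $\inv_k(\tau)$, where $\tau$ is the transmission permutation of $L$. Its target has dimension $g$ if $L$ is real and $g-1$ if it is not. Injectivity (Theorem~\ref{thm:petri}) therefore gives non-existence and reality at the same time. To prove injectivity, we multiply an element of the kernel by its conjugate. This produces a function on $C\times C$ that vanishes on the diagonal and is non-negative on pairs of conjugate points. An integral identity with positive weights (Proposition~\ref{prop:identity}) then forces the element to vanish. Pairing with the conjugate to get a positive integrand is in the spirit of Faltings' transversality theorem for real projective structures \cite{Fal}.

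In Section~\ref{sec:combinatorics} we construct the Petri map for a pair of line bundles and compute the dimension of its source. In Section~\ref{sec:construction} we construct the covers. Section~\ref{sec:positivity} contains the integral identity and the proof of injectivity. We deduce the dimension statement in Section~\ref{sec:dimension}, and finish the proofs of Theorems~\ref{thm:main} and~\ref{thm:classical} in Section~\ref{sec:reality}.

\subsection{Conventions}
We work over $\CC$. A real structure on $C$ is an antiholomorphic involution $\sigma$. The conjugate of $L=\mO_C(D)$ is $\overline L=\mO_C(\sigma D)$, and $L$ is \defi{real} if $\overline L\cong L$. Our curves have real points, so this is the same as being defined over $\RR$. For a meromorphic function $h$ we put $h^*(x)=\overline{h(\sigma x)}$.

\section{Combinatorics}\label{sec:combinatorics}

In this section $f:C\to\PP^1$ is any degree $k$ cover by a smooth curve of genus $g$, totally ramified at $q=f^{-1}(0)$ and $p=f^{-1}(\infty)$. We regard the coordinate $y$ of $\PP^1$ as a function on $C$ with divisor $kq-kp$, and we put $\theta=dy/y$. The trace from $\CC(C)$ to $\CC(y)$ is written $\Tr$.

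\subsection{Transmission loci}
The group $\Sk$ consists of the bijections $\tau:\ZZ\to\ZZ$ with $\tau(n+k)=\tau(n)+k$. By \cite[\S3]{Pfl}, each line bundle $L$ has a unique \defi{transmission permutation} $\tau=\tau_L\in\Sk$ such that for all $a,b\in\ZZ$,
\begin{align}
h^0(L(ap-bq))&=\#\{n\geq b:\tau(n)\leq a\},\label{eq:h0}\\
h^0(\omega_C\otimes L^{-1}(-ap+bq))&=\#\{m<b:\tau(m)>a\}.\label{eq:h1}
\end{align}
The \defi{shift} $\chi_\tau=\#\{n\geq0:\tau(n)<0\}-\#\{n<0:\tau(n)\geq0\}$ equals $\deg L-g$. By Riemann--Roch and periodicity, only finitely many permutations occur in each degree.

An \defi{inversion} of $\tau$ is a pair $m<n$ with $\tau(m)>\tau(n)$, and $\inv_k(\tau)$ is the number of inversions up to the equivalence generated by $(m,n)\sim(m+k,n+k)$. For permutations of the same shift, write $\tau\leq\tau'$ if the right side of \eqref{eq:h0} for $\tau$ is at most that for $\tau'$, for all $a,b$. Adding $\chi_\tau$ identifies this order with the Bruhat order of the affine symmetric group, and $\inv_k$ with its length function \cite[\S8.3]{BB}. We use two standard consequences.
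\begin{enumerate}
\item[(B1)] If $\tau<\tau'$, then $\inv_k(\tau)<\inv_k(\tau')$.
\item[(B2)] The order is generated by the relations $\tau<\tau'$ of the following form. There are $m<n$, incongruent modulo $k$, with $\tau(m)<\tau(n)$, and $\tau'$ is obtained by exchanging the values of $\tau$ at $m+jk$ and $n+jk$ for all $j$.
\end{enumerate}
The transmission locus is
\[
W^\tau(C,p,q)=\{L\in\Pic^{\chi_\tau+g}(C):\tau_L\geq\tau\}.
\]
As a scheme it is the intersection, over all $a,b$, of the corresponding translates of the determinantal schemes $W^r_d(C)$.

\begin{lem}\label{lem:bases}
Let $\tau=\tau_L$. For $n\in\ZZ$ there are rational sections $s_n$ of $L$ and $t_n$ of $\omega_C\otimes L^{-1}$, regular away from $p$ and $q$, with $s_{n+k}=ys_n$, $t_{n+k}=y^{-1}t_n$ and
\[
\ord_q s_n=n,\qquad \ord_p s_n=-\tau(n),\qquad \ord_q t_n=-n-1,\qquad \ord_p t_n=\tau(n)-1.
\]
The $s_n$ with $n\geq b$ and $\tau(n)\leq a$ form a basis of $H^0(L(ap-bq))$. The $t_m$ with $m<b$ and $\tau(m)>a$ form a basis of $H^0(\omega_C\otimes L^{-1}(-ap+bq))$.
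\end{lem}

\begin{proof}
By \eqref{eq:h0}, neither $p$ nor $q$ is a base point of $L(\tau(n)p-nq)$. By \eqref{eq:h1}, the same holds for $\omega_C\otimes L^{-1}((1-\tau(n))p+(n+1)q)$. For $0\leq n<k$ let $s_n$ and $t_n$ be general sections of these two bundles, and define the others by multiplying by powers of $y$. The sections in each proposed basis lie in the given space and have distinct orders at $q$. Their number is the dimension of that space.
\end{proof}

\subsection{The Petri map of a pair}
For a line bundle $M$, write $M_\eta$ for its space of rational sections. This is a vector space of dimension $k$ over $\CC(y)$.

\begin{dfn}
For line bundles $L$ and $M$, let
\[
N(L,M)\subset M_\eta\otimes_{\CC(y)}(\omega_C\otimes L^{-1})_\eta
\]
be the $\CC$-span of the tensors $s\otimes t$ with $s\in H^0(M(ap-bq))$ and $t\in H^0(\omega_C\otimes L^{-1}(-ap+bq))$, for all $a,b\in\ZZ$. The \defi{Petri map} of the pair is
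\[
\mu_{L,M}:N(L,M)\longrightarrow H^0(\omega_C\otimes M\otimes L^{-1}),\qquad s\otimes t\longmapsto st.
\]
\end{dfn}

For $M=L$ this is a form of the pointed Petri map of \cite[\S5]{Agg}.

\begin{lem}\label{lem:dimN}
If $\tau_L=\tau_M=\tau$, then $\dim N(L,M)=\inv_k(\tau)$.
\end{lem}

\begin{proof}
Take the sections $s_n$ of $M$ and $t_m$ of $\omega_C\otimes L^{-1}$ given by Lemma~\ref{lem:bases}. There exist $a,b$ with $m<b\leq n$ and $\tau(n)\leq a<\tau(m)$ exactly when $(m,n)$ is an inversion. So $N(L,M)$ is the span of the tensors $s_n\otimes t_m$ indexed by inversions. Since $s_{n+k}\otimes t_{m+k}=s_n\otimes t_m$, it suffices to take those with $0\leq m<k$, of which there are $\inv_k(\tau)$.

The sections $s_0,\dots,s_{k-1}$ have distinct orders modulo $k$ at $q$, so they are independent over $\CC(y)$. The same holds for $t_0,\dots,t_{k-1}$. Hence the tensors $s_{i+jk}\otimes t_m=y^j\,s_i\otimes t_m$, for $0\leq i,m<k$ and $j\in\ZZ$, are independent over $\CC$.
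\end{proof}

\begin{cor}\label{cor:tangent}
If $\tau_L=\tau$ and $\mu_{L,L}$ is injective, then $\dim T_LW^\tau(C,p,q)=g-\inv_k(\tau)$.
\end{cor}

\begin{proof}
Every inequality defining $W^\tau(C,p,q)$ is an equality at $L$. By \cite[IV, Prop.~4.2]{ACGH}, the tangent space to the determinantal scheme indexed by $(a,b)$ is the annihilator of the image of the usual Petri map of $L(ap-bq)$. Intersecting over all $a,b$ gives the annihilator of the image of $\mu_{L,L}$.
\end{proof}

\section{Construction}\label{sec:construction}

Let $P$ be admissible and let $U=\{(y,z):y\in\Omega,\ z^2=P(y)\}$. Since $P$ has even degree and is positive on $(-\infty,0]$, its positive square root extends meromorphically to a neighborhood of the closed arc $[-\infty,0]$ in $\PP^1$. Near the cut, $U$ therefore consists of two sheets $U_\pm$, on which $z=\pm\sqrt P$. Let $\Omega_1,\dots,\Omega_{k-2}$ be copies of $\Omega$, and arrange the sheets in the cyclic order
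\[
U_-,\ U_+,\ \Omega_1,\ \dots,\ \Omega_{k-2}.
\]
Each has an upper edge $\arg y=\pi$ and a lower edge $\arg y=-\pi$. Glue the upper edge of each sheet to the lower edge of the next. The monodromy around $0$ and around $\infty$ is a $k$-cycle. Adding one point $q$ over $0$ and one point $p$ over $\infty$ gives a compact connected Riemann surface $C=C_P$ and a map $f:C\to\PP^1$ of degree $k$. The other branch points are the $2g$ roots of $P$, and they are simple. So $C$ has genus $g$ by the Riemann--Hurwitz formula.

Define $\sigma$ on $U$ by $(y,z)\mapsto(\bar y,-\bar z)$, and let it send $y\in\Omega_j$ to $\bar y\in\Omega_{k-1-j}$. This reverses the cyclic order and exchanges upper with lower edges, so it respects the gluing. It is a real structure on $C$ with $f\circ\sigma=\bar f$, and it fixes $p$ and $q$. In particular,
\begin{equation}\label{eq:conj}
\tau_{\overline L}=\tau_L\quad\text{for every line bundle }L.
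\end{equation}

\begin{lem}\label{lem:monodromy}
The fiber product $C\times_{\PP^1}C$ has exactly one irreducible component besides the diagonal, and $\mO_C(p-q)$ has order exactly $k$.
\end{lem}

\begin{proof}
The monodromy group contains the cycle of all $k$ sheets and the transposition of the adjacent sheets $U_\pm$. It is therefore $S_k$, which is $2$-transitive. This proves the first claim. If $e(p-q)\sim0$ for a proper divisor $e$ of $k$, then $y=h^{k/e}$ for a function $h$ of degree $e$. We have $e>1$ because $g\geq1$. Then $\CC(h)$ is a proper intermediate field, which is impossible because $S_k$ is primitive.
\end{proof}

The feature of these covers that we exploit is that the sheets $\Omega_j$ form an unramified sector, symmetric under $\sigma$. We describe it in a logarithmic coordinate. Let
\[
S=\{w\in\CC:|\operatorname{Im}w|\leq(k-2)\pi\}.
\]

\begin{lem}\label{lem:strip}
There is a holomorphic map $\phi$ from a neighborhood of $S$ to $C$, avoiding the ramification points of $f$, such that
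\[
f(\phi(w))=(-1)^{k-1}e^w\qquad\text{and}\qquad\phi(\bar w)=\sigma\phi(w).
\]
For $u\in\RR$, the points
\[
x_j(u)=\phi\big(u+i\pi(2j-k)\big),\qquad 1\leq j\leq k-1,
\]
are $k-1$ distinct points of the fiber $f^{-1}(-e^u)$.
\end{lem}

\begin{proof}
The function $(-1)^{k-1}e^w$ identifies the strip $(2j-k)\pi<\operatorname{Im}w<(2j+2-k)\pi$ with $\Omega_j$, for $1\leq j\leq k-2$. These identifications agree with the gluing and intertwine conjugation with $\sigma$. They extend across the two boundary lines of $S$, since $f$ is unramified over $(-\infty,0)$. The points $x_j(u)$ lie on $k-1$ different seams of the gluing.
\end{proof}

We write $x_0(u)$ for the remaining point of $f^{-1}(-e^u)$. It lies on the seam from $U_-$ to $U_+$.

\begin{rmk}
The double in Example~\ref{ex:slits} is the $\zeta$-sphere, cut along the segments and their mirror images, with each side of a segment glued to its own mirror image. Put $y=-\zeta^k$. The sector $0<\arg\zeta<2\pi/k$ and its mirror image become two copies of $\Omega$, glued crosswise along the intervals $[r_{2j-1}^k,r_{2j}^k]$. Together they form $U$, and the other $k-2$ sectors are the $\Omega_j$. This identifies the double with $C_P$.
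\end{rmk}

\section{Positivity}\label{sec:positivity}

Throughout this section $C$ is a sectorial cover. Put
\[
\lambda=\frac1{k-1},\qquad [n]=\frac{\sin(\pi\lambda n)}{\sin(\pi\lambda)}=\sum_{m=0}^{n-1}e^{i\pi\lambda(2m-n+1)}\quad(n\geq0).
\]
Since $k\geq3$, we have
\begin{equation}\label{eq:weights}
\lambda<\frac2k,\qquad [k-1]=0,\qquad [k-1-n]=[n]>0\quad\text{for }1\leq n\leq k-2.
\end{equation}

\subsection{An integral identity}

\begin{prop}\label{prop:identity}
Let $\xi_\nu,\xi'_\nu$ be finitely many pairs of meromorphic differentials on $C$, regular away from $p$ and $q$, such that
\[
\ord_q\xi_\nu+\ord_q\xi'_\nu\geq0\qquad\text{and}\qquad\ord_p\xi_\nu+\ord_p\xi'_\nu\geq0.
\]
Put $h_\nu=\xi_\nu/\theta$, $h'_\nu=\xi'_\nu/\theta$ and $Q(x,x')=\sum_\nu h_\nu(x)h'_\nu(x')$. Then
\begin{multline}\label{eq:identity}
\sum_{0<|\ell|\leq k-2}\big[|\ell|\big]\int_\RR Q\big(\phi(u+i\pi\ell),\phi(u-i\pi\ell)\big)\,e^{\lambda u}\,du\\
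=\int_\RR Q\big(x_0(u),x_0(u)\big)\,e^{\lambda u}\,du,
\end{multline}
and all of the integrals converge absolutely.
\end{prop}

\begin{proof}
We first use traces to eliminate the terms that mix $x_0$ with the other points of the fiber. We then move contours inside the sector.

\textbf{Step 1}: The differential $\theta$ has simple poles at $p$ and $q$, and vanishes only at the other ramification points. So $h_\nu$ and $h'_\nu$ are holomorphic at the points where $f$ is unramified, and their orders add up to at least $2$ at each of $p$ and $q$. Near $q$ there is a local coordinate whose $k$-th power is $y$, and its absolute value is constant on fibers of $f$. The same holds near $p$ with $y^{-1}$. Hence
\begin{equation}\label{eq:decay}
Q(x,x')=O\big(\min(|y|,|y|^{-1})^{2/k}\big)\qquad\text{as } y=f(x)=f(x')\to0\text{ or }\infty.
\end{equation}

The trace of a regular differential is regular, so $\Tr h_\nu$ and $\Tr h'_\nu$ are Laurent polynomials in $y$. Therefore
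\[
T(y)=\sum_{x,x'\in f^{-1}(y)}Q(x,x')=\sum_\nu\Tr(h_\nu)\Tr(h'_\nu)
\]
is a Laurent polynomial. By \eqref{eq:decay} it tends to zero at both $0$ and $\infty$, so $T=0$. Similarly,
\[
A(x)=\sum_{x'\in f^{-1}(f(x))}\big(Q(x,x')+Q(x',x)\big)=\sum_\nu\big(h_\nu\Tr(h'_\nu)+h'_\nu\Tr(h_\nu)\big)(x)
\]
is a meromorphic function on $C$. It is holomorphic at each point where $f$ is unramified, even if the fiber through that point contains a ramification point. It also obeys the bound \eqref{eq:decay}.

\textbf{Step 2}: Write $Q_{jj'}=Q(x_j(u),x_{j'}(u))$ for $0\leq j,j'\leq k-1$. Then
\begin{align*}
\sum_{j\geq1}A(x_j(u))&=2\sum_{j,j'\geq1}Q_{jj'}+\sum_{j\geq1}(Q_{j0}+Q_{0j}),\\
0=T&=\phantom{2}\sum_{j,j'\geq1}Q_{jj'}+\sum_{j\geq1}(Q_{j0}+Q_{0j})+Q_{00}.
\end{align*}
Subtracting gives
\begin{equation}\label{eq:algebraic}
\sum_{j,j'=1}^{k-1}Q_{jj'}=\sum_{j=1}^{k-1}A(x_j(u))+Q_{00}.
\end{equation}
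We integrate this against $e^{\lambda u}\,du$. Every term is $O(e^{-2|u|/k})$ and $\lambda<2/k$, so the integrals converge absolutely.

\textbf{Step 3}: Suppose $F$ is holomorphic near the closed strip $|\operatorname{Im}w|\leq(n-1)\pi$ and is $O(e^{-2|\operatorname{Re}w|/k})$ on it. For $|c|\leq(n-1)\pi$, Cauchy's theorem applied to $F(w)e^{\lambda w}$ gives
\[
\int_\RR F(u+ic)e^{\lambda u}\,du=e^{-i\lambda c}\int_\RR F(u)e^{\lambda u}\,du.
\]
Summing over $n$ equally spaced lines, we get
\begin{equation}\label{eq:cauchy}
\sum_{m=0}^{n-1}\int_\RR F\big(u+i\pi(2m-n+1)\big)e^{\lambda u}\,du=[n]\int_\RR F(u)e^{\lambda u}\,du.
\end{equation}

Apply \eqref{eq:cauchy} to $F=A\circ\phi$ with $n=k-1$. Since $[k-1]=0$, the sum on the right side of \eqref{eq:algebraic} integrates to zero.

Next, group the terms on the left side of \eqref{eq:algebraic} by the value of $\ell=j-j'$, where $|\ell|\leq k-2$. The function
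\[
F_\ell(w)=Q\big(\phi(w+i\pi\ell),\phi(w-i\pi\ell)\big)
\]
is holomorphic near the strip $|\operatorname{Im}w|\leq(k-2-|\ell|)\pi$. Its two arguments lie in the same fiber of $f$, so it has the required decay by \eqref{eq:decay}. We have $Q_{jj'}=F_\ell(u+i\pi(j+j'-k))$. There are $n=k-1-|\ell|$ pairs with $j-j'=\ell$, and for these $j+j'-k$ takes the values $2m-n+1$ with $0\leq m<n$. By \eqref{eq:cauchy}, their total contribution is
\[
\big[k-1-|\ell|\big]\int_\RR F_\ell(u)e^{\lambda u}\,du.
\]
By \eqref{eq:weights} the coefficient is zero for $\ell=0$ and is $[|\ell|]$ otherwise. This proves \eqref{eq:identity}.
\end{proof}

\subsection{Injectivity}
The left side of \eqref{eq:identity} involves only pairs of conjugate points, with positive weights. The right side involves only the diagonal. This is exactly what is needed for our main technical result.

\begin{thm}\label{thm:petri}
For every line bundle $L$ on a sectorial cover, $\mu_{L,\overline L}$ is injective.
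\end{thm}

\begin{proof}
Write $L=\mO_C(D)$, with $D$ supported away from $p$ and $q$. Rational sections of $L$ and $\overline L$ are then functions, and rational sections of $\omega_C\otimes L^{-1}$ are differentials. The map $s\mapsto s^*$ is an antilinear bijection from $H^0(L(ap-bq))$ to $H^0(\overline L(ap-bq))$. So an element of the kernel has the form $\sum_\alpha s_\alpha^*\otimes v_\alpha\theta$, where
\[
s_\alpha\in H^0(L(a_\alpha p-b_\alpha q)),\qquad v_\alpha\theta\in H^0(\omega_C\otimes L^{-1}(-a_\alpha p+b_\alpha q)),\qquad\sum_\alpha s_\alpha^*v_\alpha=0.
\]
Define meromorphic functions on $C\times C$ by
\[
\Phi(x,x')=\sum_\alpha s_\alpha^*(x)v_\alpha(x'),\qquad \Psi(x,x')=\sum_\beta v_\beta^*(x)s_\beta(x'),\qquad Q=\Phi\Psi.
\]
With $h_{\alpha\beta}=s_\alpha v_\beta$, we can regroup the product as
\[
Q(x,x')=\sum_{\alpha,\beta}h^*_{\alpha\beta}(x)\,h_{\beta\alpha}(x').
\]
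The differential $h_{\alpha\beta}\theta$ is regular away from $p$ and $q$. It has order at least $b_\alpha-b_\beta$ at $q$ and at least $a_\beta-a_\alpha$ at $p$. The same is true of its conjugate $h^*_{\alpha\beta}\theta$, because $\theta$, $p$ and $q$ are real. These bounds change sign when $\alpha$ and $\beta$ are exchanged, so Proposition~\ref{prop:identity} applies to $Q$.

Since $\Phi(x,x)=0$, the right side of \eqref{eq:identity} is zero. On the other hand,
\[
\Phi(x,\sigma x)=\sum_\alpha\overline{s_\alpha(\sigma x)}\,v_\alpha(\sigma x)\qquad\text{and}\qquad\Psi(x,\sigma x)=\sum_\beta s_\beta(\sigma x)\,\overline{v_\beta(\sigma x)},
\]
so for all but finitely many $x$ we have
\[
Q(x,\sigma x)=|\Phi(x,\sigma x)|^2.
\]
By Lemma~\ref{lem:strip}, $\phi(u-i\pi\ell)=\sigma\phi(u+i\pi\ell)$. Hence every integrand on the left side of \eqref{eq:identity} is continuous and non-negative. The coefficients are positive, so every integrand vanishes.

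Taking $\ell=1$, we see that $\Phi$ vanishes along the arc $u\mapsto(\phi(u+i\pi),\phi(u-i\pi))$. This arc lies in $C\times_{\PP^1}C$ and not on the diagonal. By Lemma~\ref{lem:monodromy}, $\Phi$ therefore vanishes on both components of $C\times_{\PP^1}C$. The ring of rational functions on this reduced curve is $\CC(C)\otimes_{\CC(y)}\CC(C)$, and so $\sum_\alpha s^*_\alpha\otimes v_\alpha\theta=0$.
\end{proof}

\begin{cor}\label{cor:bound}
Every line bundle $L$ on a sectorial cover satisfies $\inv_k(\tau_L)\leq g$. If equality holds, then $L$ is real. If $L$ is real, then $\mu_{L,L}$ is injective.
\end{cor}

\begin{proof}
By \eqref{eq:conj}, Lemma~\ref{lem:dimN} and Theorem~\ref{thm:petri},
\[
\inv_k(\tau_L)\leq h^0(\omega_C\otimes\overline L\otimes L^{-1})=
\begin{cases}
g&\text{if }\overline L\cong L,\\
g-1&\text{otherwise.}
\end{cases}
\]
An isomorphism $\overline L\cong L$ identifies $\mu_{L,\overline L}$ with $\mu_{L,L}$.
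\end{proof}

\section{Dimension}\label{sec:dimension}

\subsection{The upper bound}
We pass from non-existence to dimension by the familiar principle that a complete family of line bundles must contain more special ones (compare \cite{EH}). The next lemma holds for any cover as in Section~\ref{sec:combinatorics}. For an irreducible closed subvariety $Z\subset\Pic^d(C)$, let $\tau_Z$ be the transmission permutation of its general point.

\begin{lem}\label{lem:divisor}
If $\dim Z>0$, then $Z$ contains an irreducible closed subvariety $Z'$ of codimension one with $\tau_{Z'}>\tau_Z$.
\end{lem}

\begin{proof}
Let $Z^\circ\subset Z$ be the dense open set where $\tau_L=\tau_Z$. By semicontinuity, it suffices to show that $Z\setminus Z^\circ$ has a component of codimension one.

Let $\mathcal P$ be a Poincar\'e bundle on $C\times\Pic^d(C)$, trivial along $\{p\}\times\Pic^d(C)$, and let $\pi$ denote projection to the second factor. On $Z^\circ$ the numbers $h^i(L(ap))$ are constant. By Grauert's theorem, the sheaves $R^i_a=R^i\pi_*\big(\mathcal P(ap)|_{C\times Z^\circ}\big)$ are vector bundles whose formation commutes with base change. They fit into exact sequences
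\[
0\to R^0_{a-1}\to R^0_a\to\mO_{Z^\circ}\to R^1_{a-1}\to R^1_a\to0,
\]
in which $R^0_a\to\mO_{Z^\circ}$ is either surjective or zero. So, up to isomorphism, neither $\det R^0_a$ nor $\det R^1_a$ depends on $a$. The first is trivial for $a\ll0$ and the second is trivial for $a\gg0$. Hence $\det R\pi_*\mathcal P(ap)$ is trivial on $Z^\circ$ for every $a$.

For $a=g-1-d$, the inverse of this determinant is the ample line bundle of a theta divisor. If $Z\setminus Z^\circ$ had no component of codimension one, this ample bundle would be trivial on the normalization of $Z$. That is impossible, since $Z$ is projective of positive dimension.
\end{proof}

\begin{prop}\label{prop:upper}
Let $C$ be a sectorial cover and let $Z\subset\Pic^d(C)$ be irreducible and closed. Then $\dim Z\leq g-\inv_k(\tau_Z)$. If equality holds, then $Z$ contains a real point.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:divisor} repeatedly. By (B1), we reach a point $L\in Z$ with $\inv_k(\tau_L)\geq\inv_k(\tau_Z)+\dim Z$. Both statements now follow from Corollary~\ref{cor:bound}.
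\end{proof}

\subsection{The lower bound}
The opposite inequality follows from the Birkhoff decomposition. We need it in families.

\begin{lem}\label{lem:lower}
Consider a family of covers as in Section~\ref{sec:combinatorics} over a smooth variety $B$. Every component of the relative transmission locus $\mathcal W^\tau$ has codimension at most $\inv_k(\tau)$ in the relative Picard scheme.
\end{lem}

\begin{proof}
Let $\mathcal B$ be the stack of rank $k$ bundles $E$ on $\PP^1$ with $\chi(E)=\chi_\tau+1$, equipped with complete flags in the fibers at $0$ and $\infty$. It is smooth of dimension $-k^2+k(k-1)=-k$. The two flags are equivalent to periodic chains of lattices: a decreasing chain at $0$ indexed by $b\in\ZZ$, and an increasing chain at $\infty$ indexed by $a\in\ZZ$. The sheaves $f_*L(ap-bq)$, formed using a Poincar\'e bundle, define a morphism from the relative Picard scheme to $\mathcal B$.

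For $\tau'\in\Sk$ with the same shift as $\tau$, define a point $E_{\tau'}$ of $\mathcal B$ as follows. Its sections over $\CC^*$ have a $\CC$-basis $(e_i)_{i\in\ZZ}$ with $ye_i=e_{i+k}$. The $b$-th lattice at $0$ is generated by the $e_i$ with $i\geq b$, and the $a$-th lattice at $\infty$ is generated by the $e_i$ with $\tau'(i)\leq a$. The Birkhoff decomposition for opposite Iwahori subgroups says that every point of $\mathcal B$ is isomorphic to exactly one $E_{\tau'}$; see \cite[Ch.~8]{PS} or \cite[\S6.2]{Kum}.

An endomorphism of $E_\tau$ sends each $e_m$, for $0\leq m<k$, to an arbitrary combination of the $e_n$ with $n\geq m$ and $\tau(n)\leq\tau(m)$. Thus $\dim\operatorname{Aut}E_\tau=k+\inv_k(\tau)$, and the point $E_\tau$ has codimension $\inv_k(\tau)$ in $\mathcal B$.

We claim that its closure is $\{E_{\tau'}:\tau'\geq\tau\}$. One inclusion is semicontinuity. For the other it suffices to treat $\tau'$, $m$ and $n$ as in (B2). For $c\in\CC$, modify $E_{\tau'}$ by using $e_{n+jk}+ce_{m+jk}$ in place of $e_{n+jk}$ in the definition of the lattices at $\infty$. For $c=0$ this is $E_{\tau'}$. For $c\neq0$, consider the basis
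\[
\tilde e_{m+jk}=e_{n+jk}+ce_{m+jk},\qquad\tilde e_i=e_i\quad\text{for }i\not\equiv m\pmod k.
\]
Because $m<n$ and $\tau(m)<\tau(n)$, the lattices at $0$ and $\infty$ are generated by the $\tilde e_i$ with $i\geq b$ and with $\tau(i)\leq a$, respectively. So the modified bundle is $E_\tau$, which proves the claim.

As a set, $\mathcal W^\tau$ is therefore the preimage of an irreducible closed substack of codimension $\inv_k(\tau)$ in a smooth stack. The bound follows.
\end{proof}

For non-emptiness and enumeration we use the following part of Aggarwal's theorem.

\begin{thm}[{\cite[Thm.~1.1(1),(2) and Appendix~A]{Agg}}]\label{thm:agg}
Over $\CC$, the locus of $(C,p,q)\in\mathcal M_{g,2}$ for which $\mO_C(p-q)$ has order exactly $k$ is irreducible. At a general point of it, $W^\tau(C,p,q)$ is non-empty whenever $\inv_k(\tau)\leq g$. If $\inv_k(\tau)=g$, its cardinality there equals the number of reduced words for $\tau+\chi_\tau$.
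\end{thm}

Given a sectorial cover $C$, let $B$ be the connected component containing it of the Hurwitz space of covers that are totally ramified over $0$ and $\infty$ and simply branched elsewhere. These covers have monodromy $S_k$ and hence no automorphisms. So $B$ is a smooth variety carrying a universal family. By Lemma~\ref{lem:monodromy}, it dominates the locus of Theorem~\ref{thm:agg}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Let $Z$ be a component of $W^\tau(C,p,q)$. Lemma~\ref{lem:lower} over a point, Proposition~\ref{prop:upper} and (B1) give
\begin{equation}\label{eq:squeeze}
g-\inv_k(\tau)\leq\dim Z\leq g-\inv_k(\tau_Z)\leq g-\inv_k(\tau).
\end{equation}
This proves the statements about emptiness and dimension. If $\inv_k(\tau)\leq g$, then the proper map $\mathcal W^\tau\to B$ is dominant by Theorem~\ref{thm:agg}. It is therefore surjective, and $W^\tau(C,p,q)$ is non-empty.
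\end{proof}

\section{Reality and smoothness}\label{sec:reality}

\subsection{Transmission loci}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Let $\inv_k(\tau)=g$ and $L\in W^\tau(C,p,q)$. By Corollary~\ref{cor:bound} and (B1), we have $\tau_L=\tau$, the bundle $L$ is real, and $\mu_{L,L}$ is injective. By Corollary~\ref{cor:tangent}, the tangent space at $L$ is zero. So $W^\tau(C,p,q)$ is finite and reduced.

It follows that the completed local ring of $\mathcal W^\tau$ at $L$ is a quotient of that of $B$ at $[C]$. It has dimension at least $\dim B$ by Lemma~\ref{lem:lower}, so the two rings are equal. Thus the proper map $\mathcal W^\tau\to B$ is finite and \'etale over a neighborhood of $[C]$. Its degree is given by Theorem~\ref{thm:agg}.
\end{proof}

To pass from real points to whole components we need the following lemma, which is not immediate because the dimension of $N(L,L)$ jumps.

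\begin{lem}\label{lem:open}
The set of $L\in\Pic^d(C)$ for which $\mu_{L,L}$ is injective is Zariski open.
\end{lem}

\begin{proof}
Let $\mathcal N_L\subset\mathcal{E}nd(f_*L)$ be the subsheaf of endomorphisms that raise orders of vanishing at $q$ and at $p$ by at least one. These sheaves form a vector bundle on $\PP^1\times\Pic^d(C)$.

Sending $s\otimes t$ to the operator $v\mapsto s\Tr(vt/\theta)$ identifies $L_\eta\otimes_{\CC(y)}(\omega_C\otimes L^{-1})_\eta$ with $\operatorname{End}_{\CC(y)}(L_\eta)$. We claim that it identifies $N(L,L)$ with $H^0(\mathcal N_L)$. The operator of a generator $s\otimes t$ is regular over $\CC^*$. The trace does not lower orders at $q$, and $\ord_qs+\ord_q(t/\theta)\geq1$, so the operator raises orders at $q$. The same holds at $p$. Hence $N(L,L)\subset H^0(\mathcal N_L)$. Conversely, put $\tau=\tau_L$. An element of $H^0(\mathcal N_L)$ is determined by its values on $s_0,\dots,s_{k-1}$, and it sends $s_m$ into $H^0\big(L((\tau(m)-1)p-(m+1)q)\big)$. By \eqref{eq:h0}, the dimensions of these $k$ spaces add up to $\inv_k(\tau)$. Lemma~\ref{lem:dimN} now gives the claim.

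For $h\in\CC(C)$, the operator of $s\otimes t$ composed with multiplication by $h$ has trace $\Tr(hst/\theta)$. Since the trace form is non-degenerate, $\ker\mu_{L,L}$ is the kernel on global sections of the map $\mathcal N_L\to(f_*\mO_C)^\vee$ given by the trace pairing. This kernel is the zeroth hypercohomology of a two-term complex of vector bundles varying algebraically with $L$. Its dimension is therefore upper semicontinuous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
By Corollary~\ref{cor:tangent} and part (1), the scheme $W^\tau(C,p,q)$ is smooth at every $L$ for which $\tau_L=\tau$ and $\mu_{L,L}$ is injective. By Corollary~\ref{cor:bound}, this includes all real $L$ with $\tau_L=\tau$.

Let $Z$ be a component. All of the inequalities in \eqref{eq:squeeze} are equalities. So $\tau_Z=\tau$, and $Z$ contains a real point by Proposition~\ref{prop:upper}. The open set of Lemma~\ref{lem:open} contains that point, and hence the general point of $Z$. Thus $W^\tau(C,p,q)$ is smooth at the general point of $Z$.
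\end{proof}

\subsection{The classical loci}
It remains to compare tensor products over $\CC$ with tensor products over $\CC(y)$.

\begin{lem}\label{lem:balanced}
If $C$ is a sectorial cover with $2k\geq g+2$, then $H^0(\omega_C(-2kp))=0$.
\end{lem}

\begin{proof}
Suppose $t$ is a non-zero section. Then $h^0(\mO_C(2kp))\geq2k-g+2\geq4$ by Riemann--Roch. Choose $v\in H^0(\mO_C(2kp))$ outside the span of $1,y,y^2$, so that $v\notin\CC(y)$. Then $v\otimes t-1\otimes vt$ is a non-zero element of $N(\mO_C,\mO_C)$ in the kernel of the Petri map. This contradicts Theorem~\ref{thm:petri}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
Let $\tau=\tau_L$, and take $s_n$ and $t_m$ as in Lemma~\ref{lem:bases}. The space $H^0(\overline L)\otimes_\CC H^0(\omega_C\otimes L^{-1})$ has the basis $s_n^*\otimes t_m$, indexed by the inversions with $m<0\leq n$ and $\tau(n)\leq0<\tau(m)$.

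Suppose that two of these inversions were equivalent, say $(m,n)$ and $(m+jk,n+jk)$ with $j\geq1$. Then $\tau(n)\leq-k$ and $\tau(m+jk)>k$. The holomorphic differential $s_nt_{m+jk}$ would vanish to order at least $2k$ at $p$, contrary to Lemma~\ref{lem:balanced}. So the inversions are pairwise inequivalent. By the proof of Lemma~\ref{lem:dimN}, the natural map
\[
H^0(\overline L)\otimes_\CC H^0(\omega_C\otimes L^{-1})\longrightarrow N(L,\overline L)
\]
is injective. Theorem~\ref{thm:petri} now gives (1). We also obtain
\[
h^0(L)\,h^1(L)\leq\inv_k(\tau_L).
\]

If $Z$ is a component of $W^r_d(C)$, this shows that $\inv_k(\tau_Z)\geq(r+1)(g-d+r)$. So $\dim Z\leq\rho(g,r,d)$ by Proposition~\ref{prop:upper}. On any curve, $W^r_d$ is non-empty when $\rho\geq0$, and all of its components have dimension at least $\rho$ \cite[V, Thm.~1.1]{ACGH}. This proves (2).

Finally, let $\rho(g,r,d)=0$ and $L\in W^r_d(C)$. The source of the injective map in (1) has dimension at least $g$. Its target has dimension at most $g$, with equality only if $L$ is real. Hence $L$ is real, $h^0(L)=r+1$, and the usual Petri map of $L$ is bijective. So $W^r_d(C)$ is finite and reduced. Its length is Castelnuovo's number \cite[V, \S1]{ACGH}, which proves (3).
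\end{proof}

\end{document}
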